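# The capacity region of the Gaussian Z-interference channel above 6 dB SINR and at very weak interference

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the capacity region of the Gaussian Z-interference channel with weak interference whenever the signal-to-interference-plus-noise ratio (SINR) at the interfered receiver is at least 3.922. We also determine it for arbitrary powers when the cross gain is small enough. In these cases we obtain the exact slope at Costa's corner point. For all parameters we determine the region to within 0.13 bit. The main tool is a sharp, dimension-free bound on the capacity of an additive-noise channel in terms of the Fisher information of the noise.

## 1. Introduction

Logarithms are natural, and $C(x)=\frac12\log(1+x)$. The Gaussian Z-interference channel is

$$Y_1=X_1+Z_1,\qquad Y_2=\sqrt g\,X_1+X_2+Z_2. \tag{1}$$

The noises are i.i.d. standard Gaussian, the messages are independent, and the average powers are at most $P_1,P_2>0$. We assume weak interference, $0<g<1$, and write $\mathcal C$ for the capacity region.

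For $0\le v\le P_1$ put

$$r_1(v)=C(v)+C\Big(\frac{g(P_1-v)}{1+gv+P_2}\Big),\qquad r_2(v)=C\Big(\frac{P_2}{1+gv}\Big),$$

and let $\mathcal S=\bigcup_v[0,r_1(v)]\times[0,r_2(v)]$. This region is achieved by Gaussian superposition coding, a special case of the Han–Kobayashi scheme [1]. User 1 sends a private codeword of power $v$ and a common codeword of power $P_1-v$, and both receivers decode the common codeword first.

### 1.1 Previous results

For $g\ge1$ the capacity region is classical [1,2]. For $g<1$ the main results are as follows.

- Costa [3] showed that (1) is equivalent to Sato's degraded interference channel [4]. The corner $v=P_1$ attains the sum capacity [4,5].
- Polyanskiy and Wu [6] proved that the other corner, $v=0$ (Costa's corner), is optimal.
- Gohari and Nair [7] and Gohari, Nair and Ng [8] improved the outer bounds and bounded the slope at that corner.
- Etkin, Tse and Wang [9] determined the region to within half a bit per real dimension.
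- Costa's "noiseberg" scheme [10] beats $\mathcal S$ for some parameters, so $\mathcal C=\mathcal S$ cannot hold in general.
- Costa, Nair, Ng and Wang [11] proposed a Gaussian extremality conjecture that would determine $\mathcal C$. Liu [12] disproved it, and recorded both the region and the exact slope at Costa's corner as open.

A recent preprint of Cioffi [13] asserts Gaussian optimality in a model that prescribes the signalling ensemble. We do not use it; our converses apply to arbitrary codes. I know of no earlier proof that determines $\mathcal C$ for any $0<g<1$ and $P_1,P_2>0$.

### 1.2 New results

Let $S_*=3.9215\ldots$ be the positive root of $\log(1+S)=2S/(1+S)$. The left side is the larger one exactly when $S>S_*$.

**Theorem 1.**

(a) If $P_2\ge S_*(1+gP_1)$, then $\mathcal C=\mathcal S$.

(b) For all $P_1,P_2$ there is $g_0>0$ such that $\mathcal C=\mathcal S$ whenever $g\le g_0$.

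(c) For all parameters, $\mathcal C$ and $\mathcal S$ coincide in the half-plane $R_2\ge C(S_*)\approx1.15$ bits.

(d) Suppose $P_2>S_*$ or $g\le g_0$. Then Costa's corner maximizes $R_1+\lambda R_2$ over $\mathcal C$ if and only if
$$\lambda\ge\frac{1+P_2-g}{gP_2}.$$

(e) For all parameters, $(R_1,R_2)\in\mathcal C$ implies $(R_1,(R_2-\delta)_+)\in\mathcal S$, where $\delta=\frac1{1+S_*}-C(1/S_*)$. This gap is less than $0.13$ bit.

**Corollary.** Theorem 1 also holds for the two-sided channel in which $Y_1=X_1+\sqrt{g'}X_2+Z_1$ and $g'\ge(1+P_1)/(1+gP_1)$. This includes the degraded channel $gg'=1$.

For a random vector $W$ with density $p_W$, let $\rho_W=-\nabla\log p_W$ and $J(W)=E|\rho_W(W)|^2$. Define

$$\psi(S)=\begin{cases}C(S),&S\ge S_*,\\[2pt] \sqrt{S_*S}/(1+S_*),&0\le S\le S_*.\end{cases}$$

**Theorem 2.** Let $X,W$ be independent random vectors in $\mathbb R^n$ with finite second moments. Suppose $\operatorname{tr}\operatorname{Cov}X\le nP$ and $J(W)\le nj$. Then

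$$I(X;X+W)\le n\,\psi(Pj).$$

No smaller continuous function can replace $\psi$ for all $n$.

For white Gaussian $X$, the bound $nC(Pj)$ follows from Costa's entropy power inequality [14]. Liu's examples [12] show that this bound can fail for general $X$. Related bounds for log-concave inputs appear in [15]. Theorem 2 allows any input, including a codebook.

### 1.3 Method

We follow the two-step converse that Yang, Liang, Shamai and Poor [16] used for the dirty multiple-access channel, and that originates in [6].

1. Entropy after Gaussian smoothing is regular under couplings. Hence a user can communicate near its interference-free capacity only if the interference can be estimated accurately.
2. Concavity of entropy power converts this into a rate bound at a less noisy receiver.

In [6,16] the first step goes through Talagrand's inequality and is tight only at the corner point. Theorem 2 is an exact version of that step. Indeed, for $W=\sqrt gX_1+Z_2$, the quantity $n-J(W)$ is the minimum mean-square error in estimating the interference from $W$. We prove Theorem 2 by applying the coupling estimate infinitesimally, along a path built from the score of $W$.

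## 2. Entropy along a path

Throughout, $Z,Z',Z''$ are standard Gaussian vectors. Call $V$ *smooth* if $V=A+\sqrt sZ$, where $s>0$, $E|A|^2<\infty$, and $Z$ is independent of $A$. We write $\rho_V$ also for $\rho_V(V)$, $\nabla F$ for the Jacobian of $F$, and $\|\cdot\|$ for the Hilbert–Schmidt norm.

We use the following standard facts about smooth $V$.

**(F1)** We have $\rho_V=E[Z\mid V]/\sqrt s$ and $\nabla\rho_V=(I-\operatorname{Cov}(Z\mid V))/s\preceq I/s$. Hence both have all moments, $E\rho_V=0$, and $E\operatorname{tr}\nabla\rho_V=J(V)\le n/s$. The function $\rho_V$ grows at most linearly [6, Prop. 2].

**(F2)** If $X$ is independent of $V$, then $\rho_{X+V}=E[\rho_V\mid X+V]$.

**(F3)** Along $V_t=V+\sqrt tZ'$, both $h$ and $J$ are $C^1$ in $t$, with $\frac d{dt}h=\frac12J$ and $\frac d{dt}J=-E\|\nabla\rho_{V_t}\|^2$ [17,18].

**(F4)** The function $t\mapsto e^{2h(V_t)/n}$ is concave [14].

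We also use that mutual information is lower semicontinuous under weak convergence of joint laws.

**Lemma 3.** Let $A,A'$ be square integrable and jointly independent of $Z$, and let $V=A+\sqrt sZ$. Then

$$h(A'+\sqrt sZ)\le h(V)+E\langle\rho_V,A'-A\rangle+\frac{E|A'-A|^2}{2s}. \tag{2}$$

Further, let $V_a=A_a+\sqrt{s(a)}Z$ on an open interval, where $a\mapsto A_a$ is $C^1$ in $L^2$ and independent of $Z$, and $s>0$ is $C^1$. Then $h(V_a)$ is locally Lipschitz, and almost everywhere

$$\frac d{da}h(V_a)=E\langle\rho_{V_a},\dot A_a\rangle+\frac{\dot s}2J(V_a). \tag{3}$$

*Proof.* We have $h(A'+\sqrt sZ)\le-E\log p_V(V+A'-A)$. The Hessian of $-\log p_V$ is at most $I/s$ by (F1), so Taylor's formula gives (2).

Suppose first that $s$ is constant. Applying (2) in both directions shows that $h(V_a)$ is locally Lipschitz. At a point of differentiability, applying (2) to increments of both signs gives (3).

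For general $s$, choose locally a constant $s_0$ with $0<s_0<s(a)$. Replace $\sqrt sZ$ by $\sqrt{s-s_0}Z'+\sqrt{s_0}Z''$ and absorb the first term into $A_a$. Since $E[Z'\mid V_a]=\sqrt{s-s_0}\,\rho_{V_a}$, this term contributes $\dot sJ(V_a)/2$. ∎

**Lemma 4.** Let $V_a$ be as in Lemma 3. Suppose that $\zeta_a\in L^2$ satisfies

$$E[\zeta_a\mid V_a]=E[\dot A_a\mid V_a]+\frac{1+\dot s}2\,\rho_{V_a}. \tag{4}$$

Let $\xi\in L^2$ be centered and independent of all these variables, and put $f(a)=I(\xi;(1-a)\xi+V_a)$. Then $f$ is locally Lipschitz, and almost everywhere

$$-2f'(a)\le E|\xi|^2+E|\zeta_a|^2 .$$

*Proof.* Write $Y=(1-a)\xi+V$, so that $f=h(Y)-h(V)$. Put $\Delta=\rho_V-\rho_Y$. By (F2),

$$J(V)-J(Y)=E|\Delta|^2=E\langle\Delta,\rho_V\rangle .$$

Also $E\langle\rho_V,\xi\rangle=0$. Thus (3) gives

$$f'=E\langle\Delta,\xi-\dot A\rangle-\frac{\dot s}2E|\Delta|^2
=E\Big\langle\Delta,\ \xi-\dot A-\frac{1+\dot s}2\rho_V\Big\rangle+\frac12E|\Delta|^2 .$$

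The vector $\Delta$ is a function of $(\xi,V)$. By (4) and the independence of $\xi$,

$$f'=E\langle\Delta,\xi-\zeta\rangle+\tfrac12E|\Delta|^2\ge-\tfrac12E|\xi-\zeta|^2=-\tfrac12\big(E|\xi|^2+E|\zeta|^2\big).\qquad∎$$

## 3. A differential equation

Put
$$N(a)=a(1-a),\qquad L(a)=\int_a^1\frac{N(x)}{x^2}\,dx=\log\frac1a-(1-a).$$
For $0<\nu\le\frac14$, solve the following equation backwards from $a=1$:

$$a\,y\,\dot y=\frac{N(a)}\nu-c,\qquad c=1-y,\qquad y(1)=1. \tag{5}$$

Call $\nu$ *good* if there is $\sigma=\sigma(\nu)\in(0,1)$ such that $y>0$ and $\dot y>0$ on $(\sigma,1)$, and $y(a)\to0$ as $a\downarrow\sigma$.

For good $\nu$ we have $0<c<\min(1,N/\nu)$ on $(\sigma,1)$. Hence $N(\sigma)\ge\nu$, and

$$s(a):=N(a)-\nu c(a)^2>0\quad\text{on }(\sigma,1).$$

Define

$$K=\int_\sigma^1\frac{c^2}{a^2}\,da,\qquad B=\int_\sigma^1\frac{s}{a^2}\,da,\qquad Q=\int_\sigma^1\dot y^2\,da .$$

Equation (5) gives

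$$\frac d{da}\frac{1-y^2}a=-\frac{c^2+2s/\nu}{a^2},\qquad
\frac d{da}\frac{c^2-c}a=\frac s{\nu a^2}-\frac{c\dot y}a .$$

Integrating these identities, and using $\nu c^2+s=N$, we obtain

$$K+\frac{2B}\nu=\frac1\sigma,\qquad \int_\sigma^1\frac{c\dot y}a\,da=\frac B\nu,\qquad \frac\nu\sigma-B=\nu K+B=L(\sigma). \tag{6}$$

**Lemma 5.** There is $\nu_*\in[0.21,\frac14)$ with the following properties.

(i) Every $\nu\in(0,\nu_*]$ is good.

(ii) For $\nu=\nu_*$, we have $(\frac14-\nu_*)Q\le B$.

(iii) If $\nu$ is good, $0<b<1$ and $\nu\le(1-b)^2/(1+2\log\frac1b)$, then $\sigma(\nu)\ge b$.

*Proof.* Put $p=\dot y$. Differentiating (5) gives

$$a\,y\,\dot p=\frac{1-2a}\nu+cp-ap^2 . \tag{7}$$

So $p(1)=0$, $\dot p(1)=-1/\nu$, and

$$c(a)=\frac{(1-a)^2}{2\nu}+O\big((1-a)^3\big). \tag{8}$$

Let $\alpha(\nu)\le\frac12$ be the smaller root of $N(a)=\nu$.

*Step 1: the bad values of $\nu$ form an open set.* Let $(\sigma,1)$ be the maximal interval on which $y>0$ and $p>0$. On it $c$ is positive, decreasing and less than $N/\nu$, so $\sigma>0$.

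If $\nu$ is bad, then $y(\sigma)>0$, so $p(\sigma)=0$ and $\dot p(\sigma)\ge0$. Now (7) gives $\sigma\le\frac12$, and (5) gives $N(\sigma)<\nu$. Hence $\sigma<\alpha(\nu)$. If $\nu$ is good, then $\sigma\ge\alpha(\nu)$.

Therefore $\nu$ is bad exactly when the solution extends, with $y>0$, to all of $[\alpha(\nu),1]$. By continuous dependence on parameters, this is an open condition in $(0,\frac14]$.

*Step 2: $\frac14$ is bad.* For good $\nu$,

$$\frac12=\int_\sigma^1y\dot y\,da<\int_\sigma^1\frac{1-a}\nu\,da,\qquad\text{so}\qquad \nu<(1-\sigma)^2. \tag{9}$$

For $\nu=\frac14$, the inequality $N(\sigma)\ge\nu$ forces $\sigma=\frac12$, which contradicts (9).

*Step 3: every $\nu\le0.21$ is good.* Suppose such a $\nu$ is bad. Then $c<1$ on $[0.3,1]$. Put $x=(1-a)/0.7$. By (8), $c>x^2$ just to the left of $a=1$, whereas $c<x^2$ at $a=0.3$.

At the largest $a\in(0.3,1)$ with $c=x^2$, we must have $p\le20x/7$. But at that point $y=1-x^2$, $a=1-0.7x$ and $N/\nu\ge10ax/3$. So (5) gives

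$$ay\Big(p-\frac{20x}7\Big)\ge\frac{10ax}3-x^2-\frac{20}7ax(1-x^2)=\frac{x(1-x)(10-18x+42x^2)}{21}>0,$$

a contradiction.

Let $\nu_*$ be the infimum of the bad values. Steps 1–3 show that $\nu_*\in[0.21,\frac14)$ and prove (i).

*Step 4: proof of (ii).* Let $\nu$ be bad. Then $\alpha=\alpha(\nu)\ge0.3$, and (5) gives $p(\alpha)=1/\alpha\le10/3$. Wherever $p=19/4$ on $[\alpha,1]$, the right side of (7) is at most

$$\frac{40}{21}+\frac{19}4-0.3\Big(\frac{19}4\Big)^2<0 .$$

So $p\le19/4$ on $[\alpha,1]$. Letting bad values decrease to $\nu_*$ shows that $p\le19/4$ on $(\sigma,1]$ for $\nu=\nu_*$. In particular $Q\le\frac{19}4\int\dot y=\frac{19}4$.

Since $p$ is bounded, letting $a\downarrow\sigma$ in (5) gives $N(\sigma)=\nu_*$. Together with (9), this gives $0.3\le\sigma<\frac12$. By (6), $B=2(1-\sigma)+\log\sigma$, which is increasing on this range. Therefore

$$B\ge1.4-\log\tfrac{10}3>0.19=0.04\cdot\tfrac{19}4\ge(\tfrac14-\nu_*)Q .$$

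*Step 5: proof of (iii).* If $\sigma<b$, then

$$1>1-y(b)^2=2\int_b^1\frac{N/\nu-c}a\,da\ge\frac{(1-b)^2}\nu-2\log\frac1b ,$$

which contradicts the hypothesis. ∎

## 4. The main estimate

Fix $a_0\in(0,1)$ and put $u_0=N(a_0)$. Let $W=A+\sqrt\varepsilon Z$ be smooth. For $u>\max(0,u_0-\varepsilon)$ define

$$W_u=A+\sqrt{\varepsilon+u-u_0}\,Z,\qquad \Phi(u)=u^2J(W_u).$$

Thus $W_{u_0}=W$. Write $\rho_u$ for the score of $W_u$. By (F1) and (F3),

$$\Phi'(u)=\frac{2\Phi(u)}u-u^2E\|\nabla\rho_u\|^2=n-E\|I-u\nabla\rho_u\|^2\le n. \tag{10}$$

**Proposition 6.** Let $X\in L^2$ be centered and independent of $W$. Let $\nu\in(0,\nu_*]$ satisfy $\nu>u_0-\varepsilon$ and $\sigma=\sigma(\nu)\ge a_0$. Then

$$2I(X;X+W)\le\frac{E|X|^2}{1-a_0}+\int_{a_0}^\sigma\frac{\Phi(N(a))}{a^2}\,da+\frac{\Phi(\nu)}\sigma-B\,d \tag{11}$$

in each of the following cases:

1. $d=\Phi'(\nu)$.
2. $\nu=\nu_*$ and $d=\dfrac{\Phi(\mu)-\Phi(\nu)}{\mu-\nu}$ for some $\mu\in(\nu_*,\frac14]$.

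*Proof.* Put $\xi=X/(1-a_0)$. We construct a path $V_a$, $a_0\le a<1$, in two stages and apply Lemma 4 to each. The first stage changes only the amount of Gaussian noise. The second also moves each point along a score field.

*First stage.* For $a_0\le a\le\sigma$ take $V_a=W_{N(a)}$. This is defined because $N(a)\ge\min(u_0,\nu)$ on that interval. The noise variance has derivative $1-2a$, so $\zeta_a=(1-a)\rho_{V_a}$ satisfies (4). Since $f(a_0)=I(X;X+W)$, Lemma 4 gives

$$2I(X;X+W)\le2f(\sigma)+(\sigma-a_0)E|\xi|^2+\int_{a_0}^\sigma\frac{\Phi(N(a))}{a^2}\,da. \tag{12}$$

*Second stage.* Let $y,c,s$ be as in Section 3, and put $U=\nu\rho_\nu(W_\nu)$. Let $F$ be a $C^1$ vector field such that $F$ and $\nabla F$, evaluated at $W_\nu$, are square integrable. With $Z'$ independent of everything else, set

$$V_a=W_\nu-y(a)F(W_\nu)+\sqrt{s(a)}\,Z',\qquad\sigma<a<1.$$

As $a\downarrow\sigma$, this converges in $L^2$ to a copy of $W_{N(\sigma)}$. Lower semicontinuity gives $f(\sigma)\le\liminf_{a\downarrow\sigma}f(a)$. As $a\uparrow1$, (2) and (8) give

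$$f(a)\le\frac{(1-a)^2E|\xi|^2}{2s(a)}\to0 .$$

Let $\varphi$ be a smooth compactly supported vector field. Integrating by parts first in $W_\nu$ and then in $Z'$,

$$E\langle\rho_\nu(W_\nu),\varphi(V_a)\rangle
=E\operatorname{tr}\big[\nabla\varphi(V_a)(I-y\nabla F)\big]
=\frac1{\sqrt s}E\big\langle(I-y\nabla F)^{\mathsf T}Z',\varphi(V_a)\big\rangle .$$

Together with (F1), this says that

$$\rho_{V_a}=E\Big[\frac U\nu+\frac y{\sqrt s}(\nabla F)^{\mathsf T}Z'\ \Big|\ V_a\Big].$$

Put $\eta=(1+\dot s)/2=1-a+\nu c\dot y$. Equation (5) gives

$$\frac\eta\nu=\dot y+\frac ca,\qquad \eta y=\frac sa .$$

Hence (4) holds with

$$\zeta_a=\frac caU+\dot y\,(U-F)+\frac{\sqrt s}a(\nabla F)^{\mathsf T}Z' .$$

The last term is orthogonal to the others, and $E|U|^2=\Phi(\nu)$. Lemma 4 and (6) therefore give

$$2f(\sigma)\le(1-\sigma)E|\xi|^2+\Gamma, \tag{13}$$

where

$$\Gamma=K\Phi(\nu)+\frac{2B}\nu E\langle U,U-F\rangle+Q\,E|U-F|^2+B\,E\|\nabla F\|^2 .$$

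When $F(W_\nu)=U$ the two middle terms are absent, so $Q$ need not be finite.

*Case 1.* Take $F=\nu\rho_\nu$. By (10) and (6),

$$\Gamma=K\Phi(\nu)+B\Big(\frac{2\Phi(\nu)}\nu-\Phi'(\nu)\Big)=\frac{\Phi(\nu)}\sigma-B\Phi'(\nu).$$

*Case 2.* Put $t=\mu-\nu$ and take $F(w)=\mu\,E\rho_\mu(w+\sqrt tZ'')$. By (F2),

$$E\langle U,F\rangle=\nu\mu J(W_\mu)=\frac\nu\mu\Phi(\mu).$$

We also have $\sqrt t\,\nabla F(w)=\mu E[\rho_\mu(w+\sqrt tZ'')Z''^{\mathsf T}]$. Bessel's inequality for the orthonormal family $1,Z''_1,\dots,Z''_n$, averaged over $w=W_\nu$, gives

$$E|F|^2+tE\|\nabla F\|^2\le\Phi(\mu).$$

By Lemma 5(ii), $Q\le B/t$. Consequently

$$\begin{aligned}\Gamma&\le K\Phi(\nu)+\frac{2B}\nu\Big(\Phi(\nu)-\frac\nu\mu\Phi(\mu)\Big)+\frac Bt\Big(\Phi(\nu)-\frac{2\nu}\mu\Phi(\mu)+\Phi(\mu)\Big)\\
&=\frac{\Phi(\nu)}\sigma-B\,\frac{\Phi(\mu)-\Phi(\nu)}t .\end{aligned}$$

In both cases, (12) and (13) give (11). ∎

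We will need the value of the last three terms of (11) on an affine function. If $\ell(u)=\ell_0+mu$, then (6) gives

$$\int_{a_0}^\sigma\frac{\ell(N(a))}{a^2}\,da+\frac{\ell(\nu)}\sigma-Bm=\frac{\ell_0}{a_0}+mL(a_0). \tag{14}$$

This value does not depend on $\nu$, so we may choose $\nu$ to suit the law of $W$.

## 5. Proof of Theorem 2

We may assume that $X$ is centered and $P>0$. We may also assume that $W$ is smooth: adding $\sqrt\varepsilon Z$ does not increase $J$, and lower semicontinuity lets us send $\varepsilon$ to $0$.

Put $S=Pj$ and $a_0=1/(1+\max(S,S_*))$. Then $u_0<0.21\le\nu_*$, and

$$\kappa:=\log\frac1{a_0}-2(1-a_0)\ge0 .$$

Let $m$ be the maximum over $u\in[u_0,\frac14]$ of

$$\frac{\Phi(u)-\Phi(u_0)}{u-u_0},$$

where the quotient means $\Phi'(u_0)$ at $u=u_0$. Let $\mu$ be a maximizer, and put $\ell(u)=\Phi(u_0)+m(u-u_0)$. Then $\Phi\le\ell$ on $[u_0,\frac14]$, with equality at $\mu$. By (10), $m\le n$.

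We apply Proposition 6 as follows.

- If $\mu\le\nu_*$, then $\Phi'(\mu)=m$, because either $\mu=u_0$ or $\mu$ is an interior maximum of $\Phi-\ell$. Use case 1 with $\nu=\mu$.
- If $\mu>\nu_*$, use case 2. Since $\Phi(\mu)=\ell(\mu)$ and $\Phi(\nu_*)\le\ell(\nu_*)$, we have $d\ge m$.

In both cases $N(\sigma)\ge\nu\ge u_0$. Since $a_0<\frac12$, it follows that $\sigma\ge a_0$ and that $N(a)\in[u_0,\frac14]$ for $a\in[a_0,\sigma]$. We may therefore replace $\Phi$ by $\ell$, and $d$ by $m$, in (11). By (14),

$$2I(X;X+W)\le\frac{E|X|^2}{1-a_0}+\frac{\Phi(u_0)}{a_0}+m\kappa
\le n\Big(\frac P{1-a_0}+a_0(1-a_0)^2j+\kappa\Big).$$

Scaling $X$ and $W$ by $k>0$ preserves the mutual information and replaces $(P,j)$ by $(k^2P,j/k^2)$. Optimizing over $k$ gives

$$\frac2nI(X;X+W)\le2\sqrt{a_0(1-a_0)S}+\kappa=2\psi(S).$$

*Sharpness.* White Gaussian $X$ and $W$ give equality when $S\ge S_*$. For smaller $S$, use independent Gaussian coordinates. On a fraction $q$ of them, give $X$ variance $S_*$ and $W$ variance $1$. On the rest, put $X=0$ and let the variance of $W$ tend to infinity. Then $Pj\to q^2S_*$, while $I/n=qC(S_*)=\psi(q^2S_*)$. Every rational $q\in[0,1]$ can occur. ∎

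## 6. An inequality for very weak interference

The next result has no restriction on the signal-to-noise ratio. It is used for Theorem 1(b).

**Proposition 7.** There is a continuous function $\theta_0:(0,1)\to(0,\frac12)$ with the following property. Let $0<\theta\le\theta_0(a_0)$, let $T$ be smooth, and put

$$W=T+\sqrt{(1-\theta)u_0}\,Z',\qquad\beta=\frac{1-\theta}{\theta(1-a_0)},$$

where $Z'$ is independent of $T$. Then every centered $X\in L^2$ independent of $W$ satisfies

$$2\beta I(X;X+W)+2h(T)-2h(W)\le\frac{\beta E|X|^2}{1-a_0}+n\big(\beta L(a_0)+\log\theta\big). \tag{15}$$

*Proof.* Put $b=a_0+u_0<1$, and define

$$\nu_2=\min\Big\{\frac{u_0}2,\ \frac{(1-b)^2}{1+2\log(1/b)}\Big\},\qquad\nu_1=\nu_2\,e^{-2/(a_0u_0)},\qquad\theta_0=\frac{a_0\nu_1}4 .$$

In the notation of Section 4, $T$ has the law of $W_{\theta u_0}$, and $\theta u_0<\nu_1$. Let $D(u)=\Phi(u)-nu$ and $M=-D'$. By (10), $M\ge0$.

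Choose $\nu\in[\nu_1,\nu_2]$ to minimize $\nu M(\nu)$. Since $\nu_2\le\frac18$, Lemma 5 shows that $\nu$ is good and that $\sigma\ge b$.

Define two measures, each of total mass $1/a_0$:

- $m_1$ is the image under $N$ of $a^{-2}da$ on $[a_0,\sigma]$, plus an atom of mass $1/\sigma$ at $\nu$.
- $m_2$ is $\beta^{-1}u^{-2}du$ on $[\theta u_0,u_0]$.

Case 1 of Proposition 6, together with (14) for $\ell(u)=nu$, gives

$$2I(X;X+W)\le\frac{E|X|^2}{1-a_0}+nL(a_0)+\int D\,dm_1+BM(\nu).$$

By (F3),

$$2h(W)-2h(T)=n\log\frac1\theta+\beta\int D\,dm_2 .$$

Write $G_i(u)=m_i((u,\infty))$. It remains to show that

$$\int D\,dm_2-\int D\,dm_1=\int_{\theta u_0}^{1/4}M\,(G_1-G_2)\,du\ \ge\ BM(\nu). \tag{16}$$

For $u<\nu_1$ we have $G_1=1/a_0\ge G_2$. For $u\ge u_0$ we have $G_2=0$.

Now let $\nu_1\le u\le u_0$. Since $|N'|\le1$, we have $N>u$ on $[a_0,a_0+u_0-u)\subset[a_0,\sigma]$. Hence $G_1(u)\ge u_0-u$. On the other hand,

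$$G_2(u)=\frac\theta{a_0(1-\theta)}\cdot\frac{u_0-u}u\le\frac{u_0-u}2 .$$

So $G_1-G_2$ is nonnegative everywhere, and is at least $u_0/4$ on $[\nu_1,\nu_2]$. The integral in (16) is therefore at least

$$\frac{u_0}4\,\nu M(\nu)\log\frac{\nu_2}{\nu_1}=\frac{\nu M(\nu)}{2a_0}\ge BM(\nu).$$

The last step uses $B\le\nu/(2\sigma)$, which follows from (6). ∎

## 7. Proof of Theorem 1

Consider codes of blocklength $n$ with vanishing error probability. Let $X_1,X_2\in\mathbb R^n$ be the independent transmitted codewords; we may center them. Put

$$T=\sqrt g\,(X_1+Z_1),\qquad W=T+\sqrt{1-g}\,Z' .$$

Then $(X_2,Y_2)$ has the law of $(X_2,X_2+W)$. By Fano's inequality, $R_1\le C(P_1)$ and

$$nR_2\le I(X_2;X_2+W)+o(n). \tag{17}$$

We also have $I(X_1;Y_1)=h(T)-\frac n2\log(2\pi eg)$ and $h(Y_2)\le\frac n2\log\big(2\pi e(1+gP_1+P_2)\big)$. Hence

$$n(R_1+R_2)\le h(T)-h(W)+\frac n2\log\frac{1+gP_1+P_2}g+o(n). \tag{18}$$

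On $[0,P_1]$, the function $r_1$ increases to $C(P_1)$ and $r_2$ decreases from $C(P_2)$. Their sum

$$\Sigma(v)=r_1(v)+r_2(v)=\frac12\log\frac{(1+v)(1+gP_1+P_2)}{1+gv}$$

is increasing.

### An outer bound for all parameters

By (F1) and the Cramér–Rao inequality, $n/(1+gP_1)\le J(W)\le n$. So there is $v\in[0,P_1]$ with $J(W)=n/(1+gv)$.

By (F3) and (F4), the entropy power of $T$ lies below the tangent line at $W$. That is,

$$h(T)-h(W)\le\frac n2\log\Big(1-\frac{(1-g)J(W)}n\Big)=\frac n2\log\frac{g(1+v)}{1+gv}.$$

Insert this in (18), apply Theorem 2 to (17), and pass to a subsequence along which $v$ converges. Every $(R_1,R_2)\in\mathcal C$ then satisfies, for some $v\in[0,P_1]$,

$$R_1\le C(P_1),\qquad R_2\le\psi\Big(\frac{P_2}{1+gv}\Big),\qquad R_1+R_2\le\Sigma(v). \tag{19}$$

**Claim.** A nonnegative pair that satisfies (19) and $R_2\le r_2(v)$ lies in $\mathcal S$.

If $R_2\le r_2(P_1)$, this follows from $R_1\le r_1(P_1)$. Otherwise $R_2=r_2(v')$ for some $v'\in[v,P_1]$. Then $R_1\le\Sigma(v)-R_2\le\Sigma(v')-r_2(v')=r_1(v')$, which proves the claim.

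### Parts (a), (c) and (e)

Under the hypothesis of (a), $P_2/(1+gv)\ge S_*$ for every $v$. In (c), the same inequality follows from (19) and $R_2\ge\psi(S_*)$, since $\psi$ is strictly increasing. In both cases the second bound in (19) reads $R_2\le r_2(v)$, and the claim applies.

For (e), differentiation shows that $\psi-C$ is largest at $S=1/S_*$, where it equals $\delta=0.0896\ldots$ nats. So $(R_2-\delta)_+\le r_2(v)$, and the claim applies to $(R_1,(R_2-\delta)_+)$.

### Part (b)

Now fix an arbitrary $v\in[0,P_1]$, and put

$$S=\frac{P_2}{1+gv},\qquad a_0=\frac1{1+S},\qquad\theta=\frac{g(1+v)}{1+gv}.$$

We have $S\in[P_2/(1+P_1),P_2]$ and $\theta\le g(1+P_1)$. Since $\theta_0$ is continuous and positive, there is $g_0(P_1,P_2)>0$ such that $\theta\le\theta_0(a_0)$ for all $g\le g_0$ and all $v$.

Scale $X_2,T,W$ by $k$, where $k^2=u_0/(1+gv)$. Then

$$k^2(1-g)=(1-\theta)u_0,\qquad \frac{k^2P_2}{1-a_0}=1-a_0 .$$

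Proposition 7 gives

$$\beta I(X_2;X_2+W)+h(T)-h(W)\le n\big(\beta C(S)+\tfrac12\log\theta\big).$$

Combining this with (17) and (18), every point of $\mathcal C$ satisfies

$$R_1+(1+\beta)R_2\le r_1(v)+(1+\beta)r_2(v).$$

This holds for every $v$, with $\beta$ depending on $v$. If $R_2\ge r_2(P_1)$, choose $v$ with $r_2(v)=R_2$, which is possible because $R_2\le C(P_2)$. Then $R_1\le r_1(v)$. If $R_2<r_2(P_1)$, use $R_1\le r_1(P_1)$. Hence $\mathcal C=\mathcal S$.

### Part (d)

By (c) or (b), the curve $(r_1(v),r_2(v))$ is the boundary of $\mathcal C$ for small $v$. Since $\mathcal C$ is convex, the endpoint $v=0$ maximizes $R_1+\lambda R_2$ exactly when

$$\lambda\ge-\frac{r_1'(0)}{r_2'(0)}=\frac{1+P_2-g}{gP_2}.\qquad∎$$

### Proof of the corollary

Revealing $X_2$ to receiver 1 shows that the two-sided capacity region is contained in $\mathcal C$. It remains to achieve $\mathcal S$.

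Treat the private codeword as noise. Each receiver then sees a Gaussian multiple-access channel from the common codeword and $X_2$. The signal-to-noise ratios at receiver 1 are at least those at receiver 2:

$$\frac{P_1-v}{1+v}\ge\frac{g(P_1-v)}{1+gv},\qquad\frac{g'P_2}{1+v}\ge\frac{P_2}{1+gv}.$$

So receiver 1 can decode and remove both codewords, and then decode the private codeword at rate $C(v)$. ∎

## 8. What remains open

When the SINR is below $S_*$ and $g>g_0$, the boundary in $R_2<C(S_*)$ is determined here only up to the gap in Theorem 1(e). In particular, we do not settle whether the noiseberg scheme is optimal where it beats $\mathcal S$. The threshold $S_*$ is exact for Theorem 2, but the conditions in Theorem 1 are only claimed to be sufficient. We have not optimized $g_0$.
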